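\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}\newcommand{\CI}{\mathcal I}
\newcommand{\CM}{\mathcal M}\newcommand{\CP}{\mathcal P}
\newcommand{\fB}{\mathfrak B}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}\newcommand{\fu}{\mathfrak u}
\newcommand{\on}{\operatorname}

\title{Microlocal approach to sporadic Nichols algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a finite dimensional Nichols algebra to every reductive prehomogeneous
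vector space with finite generic stabilizer, and prove that its Hilbert series is
the exponentiated Bernstein--Sato polynomial. We also prove finite dimensionality
for prehomogeneous flag varieties. This accounts for ten of the twelve known
sporadic Nichols algebras, including those of Fomin and Kirillov.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The negative part of a small quantum group can be read off from intersection
cohomology sheaves on the configuration spaces of a line~\cite{bfs}. Finkelberg
and Schechtman~\cite{fs} proposed to find further algebraic structure in the
microlocalization of these sheaves. By a theorem of Kapranov and
Schechtman~\cite{ks}, every Nichols algebra has such a realization. We apply the
microlocal point of view to Nichols algebras for which no Lie algebra is available
as a guide.

Twelve finite dimensional complex Nichols algebras of nontrivial indecomposable
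racks are known~\cite{hlv}; we call them \emph{sporadic}. Their dimensions are
\[12,\ 72,\ 576\ (3\text{ times}),\ 1280\ (\text{twice}),\ 5184,\
326592\ (\text{twice}),\ 8294400\ (\text{twice}).\]
They have rank one, so the theory of Weyl groupoids does not explain them, and the
large ones were found by computer. The best known are the algebras $\fB(S_d)$ of
the transpositions in $S_d$, $d=3,4,5$, which go back to Fomin--Kirillov~\cite{fk}
and Milinski--Schneider~\cite{ms}. For $d\geq6$ the algebra $\fB(S_d)$ was recently
shown to be infinite dimensional~\cite{aa}.

The same three groups are the generic stabilizers of the prehomogeneous vector
spaces which parametrize cubic, quartic and quintic algebras~\cite{wy}.
Chang~\cite{ch} related the cohomology of $\fB(S_d)$ to the Igusa zeta functions
of these spaces. He left open why prehomogeneity and finite dimensionality occur
together, and what finite dimensionality means geometrically. We show that it is a
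bound on the singular support of a factorizable sheaf, and that prehomogeneity
implies this bound.

\subsection{}\label{setup}
Let $G$ be a connected complex reductive group, $V$ a $G$-module, and $Y\subset V$
an irreducible closed $G$-stable subvariety. Let $f$ be a nonconstant relative
invariant on $Y$. Assume that $O=\{f\ne0\}$ is a single orbit $Gv_0$, and that the
stabilizer $\Gamma$ of $v_0$ is finite.

In Section~\ref{S:top} we consider the space $Q_n$ of maps
$v\colon\BA^1\to[Y/G]$, framed at infinity, such that $f(v)$ has $n$ zeros. It is
proper over the space $\BA^{(n)}$ of effective divisors of degree $n$; let $F_n$
be the fibre over $n\cdot0$. The part of the direct image of $\on{IC}(Q_n)$
supported on the main diagonal is given by a Yetter--Drinfeld module $U_n$ over
$\Gamma$. We put
\[\fB(G,Y,f):=\fB(U),\qquad U=\textstyle\bigoplus_{n\geq1}U_n.\]
Elements of $U_n$ have \emph{length} $1$ and \emph{weight} $n$. We denote by
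$\fB^l_n$ the component of length $l$ and weight $n$.

Suppose first that $Y=V$. A suitable $f$ exists whenever $G$ has an open orbit
with finite stabilizer, since such an orbit is affine. Every distinguished
nilpotent orbit and every real Schur root of an acyclic quiver gives an example.
Put $N=\deg f$. The Bernstein--Sato polynomial is given by
\[f^*(\partial)f^{s+1}=b(s)f^s,\qquad b(s)=b_0\textstyle\prod_{j=1}^N(s+r_j),\]
where $f^*$ is the dual relative invariant. The $r_j$ are rational.

\begin{Thm}\label{main}
Let $Y=V$ and $\fB=\fB(G,V,f)$.

\textup{(a)} The algebra $\fB$ is finite dimensional, of top weight $N$.

\textup{(b)} $\displaystyle\sum_{l,n}(-1)^l\dim\fB^l_n\,t^n=
\prod_{j=1}^N\bigl(1-\exp(2\pi ir_j)\,t\bigr)$.

\textup{(c)} The inverse of this polynomial is $\sum_n\chi(F_n)t^n$.
\end{Thm}

We write $[k]=1+t+\dots+t^{k-1}$.

\begin{Thm}\label{FK}
For the spaces $S^3\BC^2$, $S^2\BC^3\otimes\BC^2$, $\Lambda^2\BC^5\otimes\BC^4$
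and their discriminants, $\fB(G,V,f)$ is $\fB(S_3)$, $\fB(S_4)$, $\fB(S_5)$
respectively. Consequently the top degrees $4,12,40$ of these algebras are the
dimensions of these spaces, and their Hilbert series
\[[2]^2[3],\qquad[2]^2[3]^2[4]^2,\qquad[4]^4[5]^2[6]^4\]
are the products $\prod_j(1+\exp(2\pi ir_j)t)$.
\end{Thm}

\begin{Thm}\label{flag}
Let $H$ be a simply connected almost simple group, $P$ a maximal parabolic
subgroup, and $Y$ the cone over $H/P$ in its minimal embedding. Let $G'\subset H$
be a connected semisimple subgroup which has an open orbit on $H/P$ with finite
stabilizer. Let $G=G'\times\BC^*$, and let $f$ be the reduced equation of the
boundary. Then $\fB(G,Y,f)$ is finite dimensional.
\end{Thm}

Applied to a quadric threefold and to two varieties of pure spinors, this gives
the finite dimensionality of the five sporadic algebras of dimensions $72$, $1280$
and $326592$; see~\ref{examples}.

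\subsection{}
The Hilbert series of the individual sporadic algebras were known~\cite{hlv}. The
new results are the two general finiteness theorems and the identity with the
$b$-function. They derive these examples without any computation with generators
and relations. We do not treat the conjectures of~\cite{fs} themselves.

The spaces $Q_n$ are spaces of orbifold quasimaps~\cite{cck}. For the three spaces
of Theorem~\ref{FK} they were introduced by Chang. He proved that
$Q_n\to\BA^{(n)}$ is small for $d=3,4$, and for $d=5$ under a conjecture on the
Igusa zeta function. We give a direct proof in all three cases.
Lemma~\ref{trace} is a braided form of Radford's trace formula~\cite{ra}, and
Lemma~\ref{fourier} is a variant of Gyoja's description of the Fourier transform
of $f^s$~\cite{gy}. For another recent use of factorizable sheaves in the theory of
Nichols algebras see~\cite{as}.

\subsection{}
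Section~\ref{S:ex} treats binary cubics. Section~\ref{S:alg} computes the
Shapovalov form in the top weight. Section~\ref{S:top} constructs the sheaves.
Theorem~\ref{main} is proved in Section~\ref{S:micro}, where the same form is
computed by microlocalization. Theorems~\ref{FK} and~\ref{flag} are proved in
Sections~\ref{S:FK} and~\ref{S:flag}. Section~\ref{S:disc} lists what remains open.

\section{An example}\label{S:ex}

\subsection{Algebra}
The algebra $\fB(S_3)$ has generators $x,y,z$ and relations
\[x^2=y^2=z^2=xy+yz+zx=yx+zy+xz=0.\]
Its components have dimensions $1,3,4,3,1$, and
\[h(t):=1-3t+4t^2-3t^3+t^4=(1-t)^2(1-t+t^2).\]

\subsection{Topology}
Let $G=GL_2$ act on binary cubics, and let $f$ be the discriminant. Then $F_n$
classifies triple covers of the formal disc with discriminant $t^n$ and numbered
sheets. The set $F_1$ has $3$ points. The set $F_2$ has $5$ points: three nodes
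and two cyclic covers. The set $F_3$ has $6$ points: three cusps and three copies
of $y(y^2-t)=0$. On the other hand, $1/h(t)=1+3t+5t^2+6t^3+\cdots$.

\subsection{Discussion}
Here $b(s)=b_0(s+1)^2(s+\frac56)(s+\frac76)$, so the zeros of $h$ are the
exponentials of the zeros of $b$. The reason is that $Q_4$ contains a copy of $V$,
formed by the pencils $tv_0+w$. We shall see that the top component of the Nichols
algebra comes entirely from the point $w=0$.

\section{Algebra}\label{S:alg}

\subsection{Notations}
A graded Yetter--Drinfeld module over $\Gamma$ is a $\Gamma$-module
$U=\bigoplus_{\gamma}U^\gamma$ with $gU^\gamma=U^{g\gamma g^{-1}}$ and with a
compatible cohomological grading. The braiding is
$c(x\otimes y)=(-1)^{|x||y|}\gamma y\otimes x$ for $x\in U^\gamma$. Keeping only
the parity, we get a Yetter--Drinfeld module over $\Gamma\times\BZ/2$.

Let $U=\bigoplus_{i\geq1}U_i$ with $\dim U_i<\infty$. The Nichols algebra
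$\fB=\fB(U)$ is the sum of its components $\fB_\nu$ of multidegree $\nu=(\nu_i)$.
Such a component has length $|\nu|=\sum\nu_i$ and weight $\|\nu\|=\sum i\nu_i$. We
write $\fB_n$ for the part of weight $n$, $S$ for the antipode, and
$\Delta x=\sum x_1\otimes x_2$. Put
$h(t)=\sum_\nu(-1)^{|\nu|}\dim\fB_\nu\,t^{\|\nu\|}$.

\begin{Lem}\label{trace}
Suppose that $U$ is odd, that $\gamma$ acts trivially on $U^\gamma$, that
$\fB_N=\BC\Lambda$, and that $\fB_n=0$ for $n>N$. Then
$\sum\Lambda_1S(\Lambda_2)\,t^{\|\Lambda_2\|}=h(t)\Lambda$.
\end{Lem}

\begin{proof}
For $x$ of degree $g\in\Gamma\times\BZ/2$ put $\theta x=gx$. If $m$ is the
multiplication, then $\theta m=mc^2(\theta\otimes\theta)$ and
$S^2m=mc^2(S^2\otimes S^2)$. So $S^2\theta^{-1}$ is an algebra automorphism. It is
$-1$ on $U$, hence $(-1)^{|\nu|}$ on $\fB_\nu$.

In the braided tensor square of $\fB$ we have
$\sum\Delta(y_1)(1\otimes Sy_2)=y\otimes1$. Since $\Lambda$ is killed by all
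elements of positive weight, it follows that
$\Delta(\Lambda)(y\otimes1)=\Delta(\Lambda)(1\otimes Sy)$. Take $y=Sx$ with
$x\in\fB_n$ homogeneous. Apply to the first factor the functional $\varepsilon$
which gives the coefficient of $\Lambda$. Only the terms in which $\Lambda_2$ has
the same degree in $\Gamma\times\BZ/2$ as $x$ survive. Therefore
\[\textstyle\sum\varepsilon\bigl(\Lambda_1S(\theta x)\bigr)\Lambda_2=S^2x.\]
Thus the operator $x\mapsto\sum\varepsilon(\Lambda_1Sx)\Lambda_2$ on $\fB_n$ equals
$S^2\theta^{-1}$. Taking its trace gives the coefficient of $t^n$ in the required
identity.
\end{proof}

\subsection{The Shapovalov form}\label{shap}
Let $W$ be a finite dimensional space with an invertible operator $\tau$. Extend
the braiding to $U\oplus W$ by $c(u\otimes w)=\tau^iw\otimes u$ for $u\in U_i$, and
by the flip on $W\otimes(U\oplus W)$. This is a Yetter--Drinfeld module over
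$\Gamma\times\BZ/2\times\BZ$. The part of $\fB(U\oplus W)$ of degree one in $W$ is
$K\otimes\fB$, where $K=(\on{ad}\fB)W$ is its subspace of right
$\fB$-coinvariants~\cite[Chapter~13]{hs}. Put $K_\nu=(\on{ad}\fB_\nu)W$ and
$K_n=(\on{ad}\fB_n)W$.

\begin{Lem}\label{top}
Under the assumptions of Lemma~\textup{\ref{trace}}, $\dim K_N=\on{rk}h(\tau)$.
\end{Lem}

\begin{proof}
The fully iterated coproduct is injective on a Nichols algebra. For $y\in K$, its
components whose last factor lies in $U$ vanish by coinvariance. So $y\in K_N$ is
zero if and only if the component of $\Delta y$ in $\fB_N\otimes W$ is zero. For
\[y=\on{ad}(\Lambda)w=\textstyle\sum\Lambda_1(\tau^{\|\Lambda_2\|}w)S(\Lambda_2)\]
this component is $\Lambda\otimes h(\tau)w$, by Lemma~\ref{trace}.
\end{proof}

\section{Topology}\label{S:top}

\subsection{A review of~\cite{ks}}
Let $\BA^\nu=\prod_i\BA^{(\nu_i)}$ be the space of coloured divisors. The braiding
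of $U$, twisted by the sign, defines a local system with fibre
$\bigotimes U_i^{\otimes\nu_i}$ on the multiplicity free locus. Let $\CI^\nu$ be
its intermediate extension, a graded perverse sheaf. For $X\subset\BC$ let
$\BA^\nu_X$ be the set of divisors supported on $X$. By~\cite[\S3.3]{ks}, the
hyperbolic stalk of $\CI^\nu$ is $\fB_\nu$. In particular, forgetting the grading,
\begin{equation}\label{KS}
\chi_c(\BA^\nu_\BR,\CI^\nu)=\dim\fB_\nu.
\end{equation}
This holds in any braided abelian category with biexact tensor product, so it
applies to $U\oplus W$ and to each $\Gamma$-degree separately.

Let $a$, $a_2$, $e$ be the sum, the sum of squares and the product of the points
of a divisor. We pull them back to $\BA^\nu$ by the finite map
\[\sigma_\nu\colon\BA^\nu\to\BA^{(\|\nu\|)},\qquad(D_i)\mapsto\textstyle\sum iD_i.\]
We regard $(W,\tau)$ as a local system on $\BC^*$, and write $j$ for the inclusion
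of $\{e\neq0\}$. The vanishing cycles $\Phi$ are normalized to preserve perversity.

\begin{Lem}\label{van}
The following vanishing cycles are supported at the origin, and

\textup{(a)} $\dim\Phi_{a_2}\CI^\nu=\dim\fB_\nu$;

\textup{(b)} $\dim\Phi_aj_!(\CI^\nu\otimes e^*W)=\dim\fB_\nu\cdot\dim W$;

\textup{(c)} the map
$\Phi_aj_!(\CI^\nu\otimes e^*W)\to\Phi_aj_*(\CI^\nu\otimes e^*W)$ has rank
$\dim K_\nu$.
\end{Lem}

\begin{proof}
Order the points, and consider the arrangement of the diagonals and the coordinate
hyperplanes. On each nonzero flat, $a$ is a nonzero linear form and $a_2$ is a
nondegenerate quadratic form. This gives the assertion on supports. For any
complex $\CM$ smooth along the resulting strata of $\BA^\nu$ we have
\[\chi(\Phi_{a_2}\CM)=\chi_c(\BA^\nu_\BR,\CM),\qquad
\chi(\Phi_a\CM)=\chi_c(\BA^\nu_{\BR_{\geq0}},\CM).\]
Indeed, by additivity it suffices to take for $\CM$ the direct image of the
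constant sheaf on a flat, of dimension $k$ say. Then both sides of the first
equality are $(-1)^k$, and both sides of the second are $\delta_{k,0}$. Now (a)
and (b) follow from~\eqref{KS}.

By exactness, the rank in (c) is $\kappa_\nu=\dim\Phi_a\CM$, where
$\CM=j_{!*}(\CI^\nu\otimes e^*W)$. This $\CM$ is the sheaf attached to $U\oplus W$
with one point of colour $W$ placed at $0$. By~\eqref{KS} and~\ref{shap},
\[\chi_c(\BA^\nu_\BR,\CM)=\textstyle\sum_{\nu'+\nu''=\nu}\dim\fB_{\nu'}\dim K_{\nu''}.\]
Splitting a real divisor into its negative and nonnegative parts, we see that the
same number is $\sum\dim\fB_{\nu'}\,\kappa_{\nu''}$. Induction on $\nu$ gives (c).
\end{proof}

\subsection{Quasimaps}
We return to the setting of~\ref{setup}. Let $\CP$ be the projective line with an
orbifold point of order $|\Gamma|$ at infinity. Let $Q_n$ be the stack of the
following data: a $G$-bundle $\CE$ on $\CP$; a section $v$ of $Y_\CE$ such that
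$f(v)$ has $n$ zeros; and a trivialization of the fibre of $\CE$ at the centre of
the orbifold chart, in which $v=v_0$. It is algebraic and locally of finite type,
since the stack of $G$-bundles is. The divisor $D$ of $f(v)$ defines
$\pi\colon Q_n\to\BA^{(n)}$.

Outside $D$, the pair $(\CE,v)$ is the same thing as a $\Gamma$-torsor. So the
points of $Q_n$ have no automorphisms, and $Q_n$ is an algebraic space. It is the
disjoint union of subspaces $Q_n^\gamma$ according to the monodromy $\gamma$ at
infinity. The group $\Gamma$ acts on the framing, and
$gQ_n^\gamma=Q_n^{g\gamma g^{-1}}$. The translations of $\BA^1$ act on $Q_n$, and
so does the $|\Gamma|$-fold cover of the group of dilations.

\begin{Lem}
The morphism $\pi$ is proper.
\end{Lem}

\begin{proof}
Every $G$-bundle on $\CP$ is induced by a rational cocharacter $\lambda$ of a
maximal torus, with denominator $|\Gamma|$~\cite{mt}. Its sections take values in
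the sum $V_{\lambda\geq0}$ of the nonnegative weight spaces. Moreover
$n=\langle\vartheta,\lambda\rangle$, where $\vartheta$ is the character of $f$. The
real $\lambda$ for which $V_{\lambda\geq0}$ meets $O$ form a finite union of closed
rational cones. If $y\in V_{\lambda\geq0}\cap O$, then $\lim_{z\to0}z^\lambda y$
exists, so $\langle\vartheta,\lambda\rangle\geq0$. In case of equality the limit is
a fixed point of $\lambda$ in $O$, so $\lambda=0$. Hence only finitely many
$\lambda$ occur for a given $n$, and $Q_n$ is of finite type.

We check the valuative criterion. Take a divisor $D$ over a discrete valuation
ring $R$, and a lift over the fraction field. After a ramified extension of $R$,
the $\Gamma$-torsor extends uniquely to $\CP_R\setminus D$, by Abhyankar's lemma and
purity of the branch locus. Now $(\CE,v)$ is defined outside finitely many closed
points of the regular surface $\BA^1_R$. It extends uniquely across them, because
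$G$ is reductive and $Y$ is affine.
\end{proof}

\subsection{Factorization}\label{fact}
Put $\CF_n=R\pi_*\on{IC}(Q_n)$, where $\on{IC}$ is normalized to be the constant
sheaf in degree $0$ on the smooth locus. By the decomposition theorem, $\CF_n$ is
isomorphic to the sum of its shifted perverse cohomology sheaves, and these split
canonically according to strict supports. Define $U_n$ by requiring that the part
supported on the main diagonal $\BA^1\subset\BA^{(n)}$ be $U_n\otimes\BC_{\BA^1}[1]$.
It is a graded Yetter--Drinfeld module.

\begin{Prop}\label{dec}
We have $\CF_n\simeq\bigoplus_{\|\nu\|=n}\sigma_{\nu*}\CI^\nu$, compatibly with the
$\Gamma$-degrees. Moreover $\gamma$ acts trivially on $U_n^\gamma$.
\end{Prop}

\begin{proof}
Take disjoint discs $\Omega_k\subset\BC$, joined to infinity by disjoint paths. We
can cut and glue the $\Gamma$-torsors outside the discs, transporting the framing
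along the paths. This gives an analytic isomorphism
\[\pi^{-1}\bigl(\textstyle\prod\Omega_k^{(n_k)}\bigr)\simeq
\prod\pi^{-1}\bigl(\Omega_k^{(n_k)}\bigr).\]
Changing the paths by an elementary braid changes it by
$(x,y)\mapsto(\gamma y,x)$, where $x\in Q^\gamma$.

So near $\sum n_kp_k$ the complex $\CF_n$ is $\boxtimes_k\CF_{n_k}$. By translation
invariance, it is smooth along the diagonal stratification. The summand whose
strict support is the closure of the stratum of $\sum n_kp_k$ has stalk
$\bigotimes_kU_{n_k}[1]$. Its monodromy is the braiding of $U[1]$, that is, the
braiding of $U$ twisted by the sign. Since $\sigma_\nu$ is finite and birational
onto the closure of the stratum, this summand is $\sigma_{\nu*}\CI^\nu$.

The rotation through $2\pi$ acts on $Q_n^\gamma$ as $\gamma^{\pm1}$. It belongs to
a connected group preserving $F_n$, so it acts trivially on the stalk of
$\CF_n^\gamma$ at $n\cdot0$. The space $U_n^\gamma$ is a subquotient of this stalk.
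\end{proof}

\subsection{Meridians}\label{meridian}
Suppose that $f$ vanishes simply along a divisor which meets the smooth locus of
$Y$. Let $C\subset\Gamma$ be the conjugacy class of a small loop around this
divisor. Gluing in a transversal arc, we see that $F_1$ meets $Q_1^\gamma$ for
every $\gamma\in C$. The characteristic functions of these intersections span a
submodule $\BC C$ of $U_1=H^\bullet(F_1,\on{IC})[-1]$. Its braiding is
$x\otimes y\mapsto-xyx^{-1}\otimes x$. So $\fB(U)$ contains the Nichols algebra of
the rack $C$ with the constant cocycle $-1$.

\section{Microlocalization}\label{S:micro}

In this section $Y=V$.

\subsection{The Legendre transform}
We recall some standard facts~\cite[Chapter~2]{ki}. The set $O^*=\{f^*\ne0\}$ is a
single orbit in $V^*$. The map $\varphi=d\log f\colon O\to O^*$ is an isomorphism,
with inverse $\varphi^*=d\log f^*$. Both maps are homogeneous of degree $-1$, and
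\begin{equation}\label{leg}
f^*(\varphi(v))\,f(v)=b_0\ne0.
\end{equation}
Put $\ell=-\varphi(v_0)$. We write $j$ also for the inclusion $O\subset V$.

The deformations of $(\CE,v)$ are governed by the complex $\fg_\CE\to V_\CE$. It is
quasi-isomorphic to a torsion sheaf supported on $D$. Hence $Q_n$ is smooth. For
$x=(\CE,v)\in F_n$, after trivializing $\CE$ on $\BA^1$, we have
\begin{equation}\label{tangent}
T_xQ_n=V[t]/\fg[t]v,\qquad f(v)=ct^n,\quad c\neq0.
\end{equation}

\begin{Prop}\label{key}
Let $?$ stand for $!$ or $*$. The space $\Phi_aj_?(\CF_n\otimes e^*W)$ vanishes for
$n>N$. For $n=N$ it is the stalk at $0\in V$ of $\Phi_\ell j_?f^*W$, compatibly with
the map $j_!\to j_*$.
\end{Prop}

\begin{proof}
Since $\pi$ is proper, this space is the cohomology of $F_n$ with coefficients in
the complex $\Phi_aj_?e^*W$ on $Q_n$. Let $x=(\CE,v)\in F_n$ be a point where this
complex has a nonzero stalk.

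Let $\widetilde Q_n\to Q_n$ be the torsor of trivializations of the fibre $\CE_0$.
Its tangent space is $V[t]/t\fg[t]v$. So the evaluation
$v\mapsto v(0)$ is a submersion $\widetilde Q_n\to V$, and its vertical tangent
space is the image of $tV[t]$. The function $e$ equals $f(v(0))$ up to a unit.
Hence $j_?e^*W$ is locally a pullback from $V$, and $da$ must vanish on the
vertical space.

By~\eqref{tangent}, $d\pi(w)=c^{-1}\langle df(v),w\rangle\bmod t^n$. Therefore
\[da(w)=-\on{Res}_{t=0}\langle\varphi(v),w\rangle\,dt.\]
This vanishes on $tV[t]$ exactly when $\xi=t\varphi(v)$ is regular at $t=0$.
By~\eqref{leg},
\[f^*(\xi)=b_0c^{-1}t^{N-n}.\]
It follows that $n\leq N$.

Let $n=N$. Then $\xi(0)\in O^*$, so $v/t=\varphi^*(\xi)$ maps all of $\BA^1$ to $O$.
A $\Gamma$-torsor on $\BA^1$ is trivial, so $(\CE,v)$ is isomorphic over $\BA^1$ to
the trivial bundle with the section $tv_0$. The automorphism group $\Gamma$ of this
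pair permutes the framings transitively. So there is just one such point $x$.

The family $tv_0+w$, $w\in V$, defines a map $V\to Q_N$ sending $0$ to $x$. (The
framing extends because $V$ is simply connected.) Here $\fg[t]tv_0=tV[t]$, so this
map is \'etale at $0$ by~\eqref{tangent}. Finally,
\[f(tv_0+w)/f(v_0)=t^N-\ell(w)t^{N-1}+\dots+f(w)/f(v_0).\]
So $a$ pulls back to $\ell$, and $e$ to a nonzero multiple of $f$.
\end{proof}

\begin{Lem}\label{fourier}
Let $\tau$ be a Jordan block of size $r>N$ with eigenvalue $\exp(2\pi i\alpha)$.
Let $\mu$ be the number of roots of $b$ in $\alpha+\BZ$. Then the stalks at $0$ of
$\Phi_\ell j_!f^*W$ and $\Phi_\ell j_*f^*W$ have dimension $r$, and the map between
them has rank $r-\mu$.
\end{Lem}

Depending on the normalization of the Riemann--Hilbert correspondence, $\alpha$
should be replaced by $-\alpha$. This will not matter.

\begin{proof}
Consider a monodromic perverse sheaf whose Fourier--Sato transform is smooth near
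$\ell$. The stalk at $0$ of its vanishing cycles $\Phi_\ell$ is the fibre of this
transform at $\ell$. The Fourier--Sato transform corresponds to the Fourier
transform of $D$-modules~\cite{br,kas}. So we have to invert $f^*(\partial)$ in the
relevant $D$-modules, and compute the ranks of the resulting
$\BC[O^*]$-modules. We denote this localization by a prime.

Put $R=\BC[\epsilon]/\epsilon^r$ and $m_k=f^{\alpha+k+\epsilon}$. Let
$\CM=\BC[O]\otimes R\,m_0$, and let $\CM_k$ be the $D_V\otimes R$-submodule
generated by $m_k$. The module $\CM$ corresponds to $j_*f^*W$. For $k\ll0$ we have
$\CM_k=\CM$. For $k\gg0$, $\CM_k$ is the smallest submodule which agrees with $\CM$
on $O$, so it corresponds to $j_{!*}f^*W$.

The Lie algebra $\fg$ acts on $m_k$ through $R$, and its vector fields span the
tangent bundle of $O^*$. Hence $\CM_k'=\BC[O^*]\otimes R\,m_k$. In particular
$\CM'_k$ is coherent, hence smooth, on $O^*$. The module $(\CM/\epsilon\CM)'$ has
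rank at most one. It is nonzero, because for $k\ll0$ no power of $f^*(\partial)$
kills $f^{\alpha+k}$. So $\epsilon^i\CM'$ has rank $r-i$ for $0\leq i\leq r$. This
gives the dimension for $j_*$, and by duality for $j_!$.

The relation $f^*(\partial)m_{k+1}=b(\alpha+k+\epsilon)m_k$ gives
$\CM'_{k+1}=b(\alpha+k+\epsilon)\CM'_k$. So $\CM'_k=\epsilon^\mu\CM'$ for $k\gg0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
By Propositions~\ref{dec} and~\ref{key} and Lemmas~\ref{van}(b) and~\ref{fourier},
we have $\fB_n=0$ for $n>N$ and $\dim\fB_N=1$. This proves (a).

By Proposition~\ref{dec}, a homogeneous $u\in U^\gamma$ satisfies
$c(u\otimes u)=(-1)^{|u|}u\otimes u$. A nonzero even $u$ would generate a
polynomial algebra. So $U$ is odd, and Lemma~\ref{top} applies.

Take $W$ as in Lemma~\ref{fourier}, and compute the rank of
\[\Phi_aj_!(\CF_N\otimes e^*W)\to\Phi_aj_*(\CF_N\otimes e^*W)\]
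in two ways. By Lemmas~\ref{van}(c) and~\ref{top} it equals $\on{rk}h(\tau)$. By
Proposition~\ref{key} and Lemma~\ref{fourier} it equals $r-\mu$. So $h$ vanishes at
$\exp(2\pi i\alpha)$ to order exactly $\mu$. Since $h(0)=1$ and $h$ has real
coefficients, (b) follows.

For (c), cut $\BA^{(n)}_\BR$ into the cells indexed by the compositions of $n$. We
get
\[\chi_c(\BA^{(n)}_\BR,\CF_n)=\sum_{n_1+\dots+n_l=n}(-1)^l\prod_k\chi(F_{n_k}).\]
This is the coefficient of $t^n$ in $(\sum\chi(F_k)t^k)^{-1}$. By
Proposition~\ref{dec} and~\eqref{KS}, it is also the coefficient of $t^n$ in $h$.
\qed

\section{The Fomin--Kirillov algebras}\label{S:FK}

\subsection{}
For $d=3,4,5$ let $V$ be the corresponding space of Theorem~\ref{FK}. Let $G$ be
the image in $GL(V)$ of $GL_2$, $GL_3\times GL_2$, $GL_5\times GL_4$ respectively.
Then $\Gamma=S_d$, and $f$ is the discriminant of an algebra of rank
$d$~\cite{wy,ch}. So the meridians are the transpositions. The polynomial $f$ is
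irreducible of degree $\dim V$, so it is the determinant of the action map
$\fg\to V$. Hence $Q_n$ is smooth of pure dimension $n$.

\begin{Prop}\label{small}
We have $\dim F_n\leq n/6$, $n/4$, $n/3$ for $d=3,4,5$ respectively. In all three
cases $F_3$ is finite.
\end{Prop}

\begin{proof}
Every point of $F_n$ has a limit under the dilation by $z\to\infty$. By the
Bia\l ynicki-Birula decomposition, it suffices to bound the number $p$ of
nonpositive weights in $T_xQ_n$ at a fixed point $x$.

Trivializing $\CE$ equivariantly on $\BA^1$, we get $v(t)=t^\lambda v(1)$ for a
rational cocharacter $\lambda$. Let $\mu$ and $\alpha$ run over the weights of
$\lambda$ on $V$ and on $\fg$. Then $n=\sum\mu$, and $t^kV_\mu$ has weight $\mu-k$.
By~\eqref{tangent},
\[n-p=\sum_{\mu>0}\lceil\mu\rceil-\sum_{\alpha>0}\lceil\alpha\rceil.\]
The map $\fg[t]\to V[t]$ is injective in each weight $w\in(0,1)$. So there are at
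least as many positive $\mu\equiv w\bmod\BZ$ as positive $\alpha\equiv w\bmod\BZ$.
Hence $n-p\geq\sum_{\mu>0}\mu-\sum_{\alpha>0}\alpha$. For any numbers
$c_\mu\in[0,1]$ we obtain
\begin{equation}\label{bound}
p\leq\sum_{\mu<0}\mu+\sum_{\alpha>0}\alpha\leq\sum_\mu c_\mu\mu+\sum_{\alpha>0}\alpha.
\end{equation}

Write $\lambda=(x_1\leq x_2\leq\cdots;\ y_1\leq y_2\leq\cdots)$. For $d=3$ take
$c_\mu=\frac23$ on the weight $3x_1$, and $0$ on the others. The right side
of~\eqref{bound} is $x_1+x_2=n/6$.

For $d=4,5$ the weights are $x_i+x_j+y_k$. The tables list for each $k$ the pairs
$ij$ with $c_\mu\neq0$:
\[
\begin{array}{c|c|c}
d=4&c_\mu=1&c_\mu=\frac12\\\hline
k=1&11,12&22\\
k=2&&11
\end{array}
\qquad
\begin{array}{c|c|c}
d=5&c_\mu=1&c_\mu=\frac13\\\hline
k=1&12,13,14,15,23,24&25\\
k=2&12,13,14,23&24\\
k=3&12,13&23\\
k=4&&12
\end{array}
\]
The right side of~\eqref{bound} is $\frac14(8\sum x_i+6\sum y_k)=n/4$ for $d=4$,
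and $\frac13(16\sum x_i+10\sum y_k)=n/3$ for $d=5$.

It remains to exclude $d=5$, $n=3$, $p=1$. In this case~\eqref{bound} consists of
equalities. So the four weights with $c_\mu=\frac13$ vanish, and the weights with
$c_\mu=0$ are nonnegative. In terms of $g_i=x_{i+1}-x_i$ this gives
\[g_1\leq g_3,\qquad g_1\leq g_4\leq g_2,\qquad
3g_2+2g_3+g_4-g_1=n/6=\tfrac12.\]
The element $\gamma=\exp(2\pi i\lambda)$ fixes $v(1)\in O$. So it has order at most
$6$, and it has the same eigenvalues on $\fg$ and on $V$. In particular each $g_i$
is $0$ or at least $\frac16$. Thus either $g_2=\frac16$ or $g_3=\frac14$, and the
other $g_i$ vanish. Call the nonzero value $g$. The weights on $\fg$ are $0,\pm g$.
But $V$ has the weight $x_4+x_5+y_4=2g$, which is congruent to none of them modulo
$\BZ$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{FK}}
The complex $\CF_n[n]$ is selfdual. So $U_n\ne0$ implies $H^k(F_n)\neq0$ for some
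$k\geq n-1$. By Proposition~\ref{small} this is impossible for $n\geq2$. Hence
$U=U_1$, and by Theorem~\ref{main} the Hilbert series is
$\prod(1+\exp(2\pi ir_j)t)$.

The $b$-functions are tabulated in~\cite[Appendix]{ki}. The multiplicities of the
$r_j$ are as follows:
\[
\begin{array}{c|ccccc}
r_j&1&1\pm\frac16&1\pm\frac14&1\pm\frac13&1\pm\frac1{10},\ 1\pm\frac3{10}\\[2pt]\hline
\text{factor}&1+t&1+t+t^2&1+t^2&1-t+t^2&[5]\\\hline
d=3&2&1&0&0&0\\
d=4&4&2&2&0&0\\
d=5&8&4&4&4&2
\end{array}
\]
This gives the three stated products. Their linear terms show that
$\dim U_1=\binom d2$. By~\ref{meridian}, $U_1$ is spanned by the transpositions,
with the cocycle $-1$. \qed

The cocycle used by Fomin and Kirillov is twist equivalent to $-1$, so it gives
the same Hilbert series~\cite{ve}.

\section{Flag varieties}\label{S:flag}

We now prove Theorem~\ref{flag}. The spaces $Q_n$ are in general singular here. We
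replace the Legendre transform by the functional equation of an Eisenstein series.

\subsection{The opposite parabolic}\label{opp}
The open orbit in $H/P$ is affine, so its complement is a divisor. Its equation $f$
is a $G'$-invariant on $Y$, of degree $\delta$ say. Let $\varpi$ be the fundamental
weight of $P$.

Choose a maximal compact subgroup of $H$ containing one of $G'$, and an invariant
Hermitian norm on $V$. Choose $v_0$ so that it maximizes $|f(v)|/\|v\|^\delta$ on
$Y$. We may assume that $P$ stabilizes $\BC v_0$. Let $P^-$ be the image of $P$
under the Cartan involution. This involution preserves $G'$, so $P^-$ lies in the
open $G'$-orbit of $H/P^-$. Since $v_0$ is a critical point, the functional
\[\xi(Z)=\langle d\log f(v_0),Zv_0\rangle,\qquad Z\in\fh,\]
equals $\delta(Zv_0,v_0)/\|v_0\|^2$. Thus $\xi$ is $\delta\varpi$ on the Levi
subalgebra $\fp\cap\fp^-$, and vanishes on both nilradicals.

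\subsection{An Eisenstein series}
Spread out these data, and reduce them to a finite field $\BF_q$ of large
characteristic over which $H$ is split. Fix a nontrivial additive character $\psi$.
Let $\CE$ be a $G'$-bundle on $\BP^1$ trivialized at $\infty$, and put
\[E(T)=\sum_x\psi\bigl(a_2(\on{div}f(x))\bigr)\,T^{\deg x}.\]
Here $x$ runs over the sections of $(H/P)_\CE$ with $x(\infty)=P$.

Let $\check\fu$ be the dual nilradical of $P$. We give the root space of a coroot
$\check\alpha$ the bidegree
$(i,k)=(\langle\varpi,\check\alpha\rangle,\on{ht}\check\alpha)$. The principal
nilpotent $\mathbf e$ of the dual Levi subalgebra acts with bidegree $(0,1)$. Put
\[m_{ik}=\dim(\check\fu/\mathbf e\check\fu)_{i,k},\qquad M=\textstyle\sum i\,m_{ik}.\]
Summing over the effective divisors on $\BA^1$, put
\[L_i(T)=\sum_D\psi(i\delta a_2(D))T^{\deg D},\qquad
E^*(T)=E(T)\prod_{i,k}L_i(q^{k-1}T^i)^{m_{ik}}.\]
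The function $a_2$ is equidistributed in each degree $\geq2$. So $L_i$ is a
polynomial of degree exactly one, whose leading coefficient is a Gauss sum.

\begin{Prop}\label{eis}
$E^*(T)$ is a polynomial of degree at most $M$.
\end{Prop}

\begin{proof}
Put $u=1/t$. Let $\omega$ be the character of $\BF_q((u))^*$ which is trivial on
$\BF_q^*u^\BZ$ and sends $1+c_1u+c_2u^2+\cdots$ to $\psi(c_1^2-2c_2)$. Its value on
a polynomial is $\psi(a_2)$ of the divisor. It extends to a Hecke character
unramified outside $\infty$. Then $E(T)$ is the value at $\CE$ of the Eisenstein
series induced from the character $\omega^{-\delta}\circ\varpi$ of $P$. The section
is spherical at the finite places. On $H(\BF_q[[u]])$ it is
\[\phi(g)=\omega(f(g^{-1}v_0))\ \text{ if }g\bmod u\in P,\qquad
\phi(g)=0\ \text{ otherwise.}\]
Such a series is rational in $T$, satisfies the functional equation, and has only
the poles of its constant term along a Borel subgroup~\cite{mw,bl}.

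\emph{Poles.} The constant term is a sum over the minimal coset representatives $w$
in the Weyl group. Let $\Sigma_w$ be the set of coroots of $\check\fu$ which $w$
makes negative. The intertwining operator at $\infty$ is holomorphic, since all the
characters $\omega^{i\delta}$ involved are ramified. By the Gindikin--Karpelevich
formula, the finite places contribute
\[c_w(T)=\prod_{\check\alpha\in\Sigma_w}\frac{L_i(q^kT^i)}{L_i(q^{k-1}T^i)},\]
where $(i,k)$ is the bidegree of $\check\alpha$. The coroots outside $\Sigma_w$ span
an $\mathbf e$-stable subspace. So $\Sigma_w$ indexes a basis of a quotient
$\BC[\mathbf e]$-module of $\check\fu$, and
\[\#(\Sigma_w)_{i,k}-\#(\Sigma_w)_{i,k-1}\leq m_{ik}.\]
Thus the factor $E^*/E$ clears the denominator of each $c_w$, and $E^*$ has no
poles in $\BC^*$. Being a power series in $T$, it is a polynomial.

\emph{Degree.} It suffices to show that $E(T)$ is bounded as $T\to\infty$. The
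functional equation reads $E=c_{w_0}E^-$. Here $w_0$ is the longest representative,
and $E^-$ is the Eisenstein series for $P^-$ whose section at $\infty$ is
\[\phi^-(g)=\int\phi(ng)\,dn,\]
the integral being over the unipotent radical of $P^-$. The factor $c_{w_0}$ is
bounded as $T\to\infty$.

Right translation by $1+u^2Z+\cdots$ multiplies $\phi$ by $\psi(2\xi(Z))$. The same
holds for $\phi^-$. Let $\phi^-(g)\ne0$ for some $g\in H(\BF_q[[u]])$ with reduction
$\bar g$. Comparing with the left equivariance under $P^-$, we find that
$\on{Ad}^*(\bar g)\xi\in\xi+(\fp^-)^\perp$. By~\ref{opp} this affine space is a single
$P^-$-orbit, and the stabilizer of $\xi$ is $P\cap P^-$. Hence $\bar g\in P^-$. For
such $g$ the integral runs over integral points $n$, so it does not depend on $T$.

Therefore, for large $|T|$, the series $E^-(T)$ is a sum of constant multiples of
$T^{-\deg x^-}$, over the sections $x^-$ of $(H/P^-)_\CE$ with $x^-(\infty)=P^-$.
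These sections meet the open orbit, whose complement is an ample divisor. So
$\deg x^-\geq0$, and $E^-$ is bounded.
\end{proof}

\subsection{The end of the proof}
We claim that for $n>\delta M$ the component of $\fB_n$ of degree $1\in\Gamma$
vanishes. Let $\CF=\CF_n^1$ be the corresponding summand of $\CF_n$. By
Proposition~\ref{dec} and Lemma~\ref{van}(a), we have to show that
$\Phi_{a_2}\CF=0$.

A point of $Q_n^1$ consists of a bundle $\CE$ and a section $x$ as above, together
with the divisor $D'$ of zeros of $v$. Its image under $\pi$ is
$\on{div}f(x)+\delta D'$. So we may assume that $n=\delta m$ with $m>M$.

A deformation of this point is a deformation of the arcs of $v$ at the points of
its divisor, modulo infinitesimal gauge transformations, and these act freely. So
$Q_n$ is a finite dimensional formal model of a product of arc spaces of $Y$.
By~\cite[\S1]{bns}, the trace of Frobenius on $\on{IC}(Q_n)$ is the product of the
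values of the IC function of the arc space. For our $Y$ this function is computed
in~\cite[Theorem~7.3]{bfgm}; see also~\cite{bk}. On an arc over $\BF_q$ vanishing to
order $r$, it is the coefficient of $T^r$ in
\[\textstyle\prod_{i,k}(1-q^{k-1}T^i)^{-m_{ik}}.\]
Hence the sum over $D'$ produces the factor $E^*/E$, and
\[\sum_{D\in\BA^{(n)}(\BF_q)}\on{tr}(\on{Fr},\CF_D)\,\psi(a_2(D))=
\sum_\CE\frac{\text{coefficient of $T^m$ in }E^*}{|\on{Aut}\CE|}=0\]
by Proposition~\ref{eis}. The same holds over every finite extension of $\BF_q$.

Over $\BC$, the complexes $a_{2!}\CF$ and $a_{2*}\CF$ are smooth on $\BC^*$ by
homogeneity. Since the origin is the only stratified critical point, both have
vanishing cycles $\Phi_{a_2}\CF$ at $0$, and the cone of $a_{2!}\CF\to a_{2*}\CF$
has constant cohomology sheaves. For our fixed $n$, choose a reduction in which
these properties persist and these complexes are tame. Let $\mathcal L_\psi$ be the
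Artin--Schreier sheaf. Then the map
\[H_c^\bullet(\BA^1,a_{2!}\CF\otimes\mathcal L_\psi)\to
H^\bullet(\BA^1,a_{2*}\CF\otimes\mathcal L_\psi)\]
is an isomorphism, and both sides have the dimension of $\Phi_{a_2}\CF$. The
complex $\CF$ is pure, so by Deligne's theorem this cohomology is pure. The
alternating traces of all powers of Frobenius on it vanish, so it is zero. This
proves the claim.

Consider a product of at least $|\Gamma|(\delta M+1)$ homogeneous elements of $U$.
Two of its initial segments have the same $\Gamma$-degree and lengths differing by
more than $\delta M$. The subword between them vanishes by the claim. So the
augmentation ideal of $\fB$ is nilpotent. A product of nonzero elements of distinct
summands $U_i$ is nonzero in a Nichols algebra. Hence only finitely many $U_i$ are
nonzero, and $\fB$ is finite dimensional. \qed

\subsection{Three examples}\label{examples}
In the table, $\overline\Gamma$ is the generic stabilizer in the adjoint group of
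$G'$.
\[
\begin{array}{c|c|c|c|c|c}
G'&\text{orthogonal module}&H/P&\overline\Gamma&\text{index}&M\\\hline
SL_2&S^4\BC^2&\text{quadric in }\BP^4&A_4&3&3\\
Sp_4&S^2\BC^4&OG(5,10)&\BF_5\rtimes\BF_5^*&8&2\\
Sp_6&\Lambda^2_0\BC^6&OG(7,14)&\BF_7\rtimes\BF_7^*&12&3
\end{array}
\]
The first row is classical, and the other two are due to Rizzoli~\cite{ri}. The
variety $Y\setminus0$ is simply connected. The invariant $f$ is irreducible, since
two different factors would give a nonconstant invariant function on $H/P$. So the
class $C$ of meridians generates $\Gamma$. Its image $\overline C$ in
$\overline\Gamma$ is therefore a class of elements of order $3$, $4$, $6$
respectively.

By~\ref{meridian}, the Nichols algebra of $\overline C$ with the cocycle $-1$ is a
subquotient of $\fB(G,Y,f)$. So it is finite dimensional, and so is its dual, which
belongs to $\overline C{}^{-1}$. These are the algebras of the tetrahedron and of
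the affine racks of orders $5$ and $7$ in~\cite{hlv}.

The determinant of the action of $G'$ is an anticanonical section, so $\delta$ is at
most the index of $H/P$. Our bound $\delta M$ is thus at most $9$, $16$, $36$. These
are exactly the known top degrees.

\section{Discussion}\label{S:disc}

\subsection{Desiderata}
Two sporadic algebras are not obtained above: the algebra of $4$-cycles in $S_4$,
and the algebra of dimension $5184$. For flag varieties we have proved finite
dimensionality only. We expect an analogue of Theorem~\ref{main}(b) in which the
intertwining operator from $P$ to $P^-$ replaces the Fourier transform. Our
arguments concern Nichols algebras; they do not reprove that $\fB(S_5)$ is
quadratic.

\subsection{Lusztig's symmetries}
If $f$ has several irreducible factors, then the divisors are coloured. One can tilt
the function $a$ by giving each colour its own coefficient, as in~\cite{fs}. It
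would be interesting to identify the resulting half-monodromies with the
reflections of $\fB(G,V,f)$, and with the partial Fourier transforms of $V$.

\begin{thebibliography}{99}
\bibitem{aa} N.~Andruskiewitsch, I.~Angiono, I.~Heckenberger, S.~Lentner,
C.~Reiher, L.~Vendramin, \emph{Higher Fomin--Kirillov algebras are
infinite-dimensional}, arXiv:2610.10144.
\bibitem{bl} J.~Bernstein, E.~Lapid, \emph{On the meromorphic continuation of
Eisenstein series}, J. Amer. Math. Soc. \textbf{37} (2024).
\bibitem{bfs} R.~Bezrukavnikov, M.~Finkelberg, V.~Schechtman, \emph{Factorizable
sheaves and quantum groups}, Lecture Notes in Math. \textbf{1691} (1998).
\bibitem{bns} A.~Bouthier, B.~C.~Ng\^o, Y.~Sakellaridis, \emph{On the formal arc
space of a reductive monoid}, Amer. J. Math. \textbf{138} (2016).
\bibitem{bfgm} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, I.~Mirkovi\'c,
\emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math.
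\textbf{8} (2002).
\bibitem{bk} A.~Braverman, D.~Kazhdan, \emph{Normalized intertwining operators and
nilpotent elements in the Langlands dual group}, Moscow Math. J. \textbf{2} (2002).
\bibitem{br} J.-L.~Brylinski, \emph{Transformations canoniques, dualit\'e
projective, th\'eorie de Lefschetz, transformations de Fourier et sommes
trigonom\'etriques}, Ast\'erisque \textbf{140--141} (1986).
\bibitem{ch} K.~Chang, \emph{Hurwitz spaces, Nichols algebras, and Igusa zeta
functions}, arXiv:2306.10446.
\bibitem{cck} D.~Cheong, I.~Ciocan-Fontanine, B.~Kim, \emph{Orbifold quasimap
theory}, Math. Ann. \textbf{363} (2015).
\bibitem{fs} M.~Finkelberg, V.~Schechtman, \emph{Microlocal approach to Lusztig's
symmetries}, arXiv preprint (2014).
\bibitem{fk} S.~Fomin, A.~N.~Kirillov, \emph{Quadratic algebras, Dunkl elements,
and Schubert calculus}, Progr. Math. \textbf{172} (1999).
\bibitem{gy} A.~Gyoja, \emph{Theory of prehomogeneous vector spaces without
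regularity condition}, Publ. RIMS \textbf{27} (1991).
\bibitem{hlv} I.~Heckenberger, A.~Lochmann, L.~Vendramin, \emph{Nichols algebras
with many cubic relations}, Trans. Amer. Math. Soc. \textbf{367} (2015).
\bibitem{hs} I.~Heckenberger, H.-J.~Schneider, \emph{Hopf algebras and root
systems}, Math. Surveys Monogr. \textbf{247} (2020).
\bibitem{ks} M.~Kapranov, V.~Schechtman, \emph{Shuffle algebras and perverse
sheaves}, Pure Appl. Math. Q. \textbf{16} (2020).
\bibitem{kas} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Springer
(1990).
\bibitem{ki} T.~Kimura, \emph{Introduction to prehomogeneous vector spaces},
Transl. Math. Monogr. \textbf{215} (2003).
\bibitem{mt} J.~Martens, M.~Thaddeus, \emph{Variations on a theme of
Grothendieck}, Compos. Math. \textbf{152} (2016).
\bibitem{ms} A.~Milinski, H.-J.~Schneider, \emph{Pointed indecomposable Hopf
algebras over Coxeter groups}, Contemp. Math. \textbf{267} (2000).
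\bibitem{mw} C.~M\oe glin, J.-L.~Waldspurger, \emph{Spectral decomposition and
Eisenstein series}, Cambridge Univ. Press (1995).
\bibitem{ra} D.~Radford, \emph{The trace function and Hopf algebras}, J. Algebra
\textbf{163} (1994).
\bibitem{ri} A.~Rizzoli, \emph{Generic stabilizers for simple algebraic groups
acting on orthogonal and symplectic Grassmannians}, arXiv:2308.08214.
\bibitem{ve} L.~Vendramin, \emph{Nichols algebras associated to the transpositions
of the symmetric group are twist-equivalent}, Proc. Amer. Math. Soc. \textbf{140}
(2012).
\bibitem{wy} D.~Wright, A.~Yukie, \emph{Prehomogeneous vector spaces and field
extensions}, Invent. Math. \textbf{110} (1992).
\bibitem{as} \emph{On the Andruskiewitsch--Schneider conjecture},
arXiv:2612.22198.
\end{thebibliography}

\end{document}
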